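\documentclass[leqno, a4paper, 10pt]{amsart}
\usepackage{amsmath, amssymb, a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\numberwithin{equation}{section}

\begin{document}

\title{GEOMETRIC ENTROPY AND SECONDARY CLASSES OF FOLIATIONS. ALMOST INVARIANT METRICS AND A VANISHING THEOREM IN ARBITRARY CODIMENSION}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a $C^2$ foliation of a closed manifold has positive geometric entropy as soon as one of its residual secondary classes, for instance its Godbillon-Vey class, is nonzero. This was known in codimension one, and we obtain it in every codimension. More precisely, we bound each Weil measure by a power of the entropy. The approach is to use the independence of these invariants from the transverse metric, and to compute them with a metric that is almost preserved by the holonomy. The main step is the construction of such metrics. It relies on a duality argument and on an inequality of Pesin type for random holonomy paths.
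\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the dynamical meaning of the secondary characteristic classes of foliations. The problem is whether a foliation with a nonzero Godbillon-Vey class, or with some other nonzero residual class, must have positive geometric entropy in the sense of Ghys-Langevin-Walczak~\cite{GLW}. In codimension one the answer has been known since the 1980s. In higher codimension the problem has, to our knowledge, remained open (see the surveys~\cite{Hu02, Hu09}). We prove two results about a $C^2$ foliation $\cF$ of any codimension $q$ on a closed manifold $M$, with geometric entropy $h(\cF)$.

The first result solves this problem (Theorem~\ref{thm:main}). If $h(\cF)=0$, then all the residual secondary classes of $\cF$ vanish, and so do all its Weil measures. In general, a Weil measure of degree $d$ is bounded by a multiple of $h(\cF)^d$. No assumption is made on the growth of the leaves, and no invariant measure is required.

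The second result says that the entropy controls how far $\cF$ is from being Riemannian (Theorem~\ref{thm:metrics}). For a metric $g$ on the normal bundle, let $|\nabla g|$ be the rate at which the holonomy distorts $g$. We show that
\begin{equation}\label{eq:intro}
 \inf_g \big\| \,|\nabla g|\, \big\|_{L^p(M)}\leq C\,h(\cF) \qquad \text{for all $p\in[1,\infty)$}.
\end{equation}

Let us recall the earlier work. In codimension one, Duminy proved that a nonzero Godbillon-Vey class forces a resilient leaf (see~\cite{CC84}), and such a leaf produces entropy~\cite{GLW}. Hurder-Langevin~\cite{HL} gave an ergodic proof, which applies to the Godbillon measure of $C^1$ foliations (see also~\cite[Corollary~19.12]{Hu09}). In arbitrary codimension, Heitsch-Hurder~\cite{HH} localized the residual classes by means of Weil measures. Hurder~\cite{Hu86} showed that these classes vanish when almost all leaves have subexponential growth, and Hurder-Katok~\cite{HK} obtained vanishing theorems under amenability assumptions. Zero entropy implies neither hypothesis, as is seen by suspending a free group of rotations of $\bS^2$. It is also known that a nonzero residual class forces exponential growth of the \emph{derivative} of the holonomy on a set of positive measure (see~\cite{Hu09}). The difficulty is to pass from infinitesimal expansion to the separation of actual points. When $q\geq 2$ this cannot go through resilient leaves (see Example~\ref{ex:resilient}).

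Our strategy has a parallel in the work of Ponge-Wang~\cite{PW} on the index formula in conformal geometry. There the failure of a group to preserve a metric appears as the twist of a spectral triple~\cite{CM}. Ponge-Wang show that the Connes-Chern character is the same for all metrics in the conformal class. They then evaluate it on the invariant metric supplied by the Ferrand-Obata theorem, for which the twist disappears. For a foliation the twist is the leafwise form $g^{-1}\nabla g$, and the Weil measures are integrals of polynomials in this form which do not depend on $g$. The freedom to vary $g$ is already central in~\cite{HH, Hu86, HK}. What has to be found is a substitute for the Ferrand-Obata theorem whose only hypothesis concerns the entropy. This is the role of~(\ref{eq:intro}).

The proof of~(\ref{eq:intro}) has two parts. First, we allow Finsler-type norms instead of metrics, which makes the search for an almost invariant one a linear problem. As in Sullivan's theory of foliation cycles~\cite{Su}, the Hahn-Banach theorem identifies the obstruction. It is a stationary random holonomy path with an absolutely continuous origin and a positive Lyapunov exponent. We return to metrics by the Binet-Legendre construction~\cite{MT}. For cocycles over a single transformation, almost invariant metrics were obtained by Bochi-Navas~\cite{BN} by another method.

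Second, we bound the exponent of any such random path by the entropy (Theorem~\ref{thm:pesin}). For one volume-preserving diffeomorphism this follows from Pesin's formula~\cite{Pe, Ma}. Here the path is correlated with its origin in an arbitrary way, and so the law of the origin given the sequence of holonomy maps may be singular, or even atomic. We therefore argue geometrically: a set of origins that the holonomy does not separate lies close to a hyperplane at most scales, and hence has exponentially small volume.

Sections~\ref{sec:classes} and~\ref{sec:entropy} collect the background on secondary classes and entropy. In Section~\ref{sec:pesin}, we compare Lyapunov exponents with the entropy. In Section~\ref{sec:metrics}, we construct the almost invariant metrics. In Section~\ref{sec:vanishing}, we derive the vanishing theorem and some consequences.

For $q\leq 2$ all the secondary classes are residual. For $q\geq 3$ there also are non-residual classes, the first one being $y_3c_2$ in codimension three. They involve transverse derivatives of the metric, and we make no claim about them.

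\section{Secondary Classes and Weil Measures}\label{sec:classes}
In this section, we recall the definition of the residual classes and estimate them in terms of a transverse metric. We refer to~\cite{Bo, HH} for further details.

Throughout the paper $M$ is a closed Riemannian manifold and $\cF$ is a $C^2$ foliation of $M$ of codimension $q\geq 1$, with normal bundle $Q$. The linear holonomy defines a flat connection on $Q$ along each leaf. We fix once and for all a Bott connection $\nabla$, i.e., a connection on $Q$ extending these flat connections. We obtain it by gluing the trivial connections of foliation charts. Metrics on $Q$ are assumed to be $C^1$. The forms below are then continuous and have continuous differentials in the sense of distributions. If $M$ is not orientable, the test forms $\varphi$ and $\psi$ take values in its orientation bundle.

\begin{definition}
Let $g$ be a metric on $Q$ and set $\theta_g=g^{-1}\nabla g$. The \emph{distortion} of $g$ is the function
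\begin{equation*}
 |\nabla g|(m):=\sup\left\{ \|\theta_g(X)\|_g;\ X\in T_m\cF,\ |X|\leq 1\right\}, \qquad m\in M,
\end{equation*}
where $\|\cdot\|_g$ is the operator norm defined by $g$ itself.
\end{definition}

As $\theta_g(X)$ is $g$-symmetric, $\|\theta_g(X)\|_g$ is the supremum of $|X\log g(v,v)|$ over the nonzero local sections $v$ that are parallel along the leaf. Thus $|\nabla g|=0$ exactly when $g$ is holonomy invariant.

Let $c_1,\ldots,c_q$ be the Chern polynomials on $\mathfrak{gl}_q(\R)$, and let $R_t$ be the curvature of $\nabla+\frac t2\theta_g$. For $t=1$ this connection preserves $g$, and so $c_i(R_1)=0$ for odd $i$. For such $i$ the form
\begin{equation*}
 y_i(g):=-\frac i2\int_0^1c_i(\theta_g,R_t,\ldots,R_t)\,dt
\end{equation*}
satisfies $dy_i(g)=c_i(R_0)$. Given a non-empty set $I=\{i_1<\cdots<i_s\}$ of odd integers $\leq q$ and a multi-index $J=(j_1,\ldots,j_r)$, we set
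\begin{equation*}
 y_I(g)=y_{i_1}(g)\wedge\cdots\wedge y_{i_s}(g), \qquad c_J=c_{j_1}(R_0)\wedge\cdots\wedge c_{j_r}(R_0).
\end{equation*}
We write $d_I=\sum_{i\in I}(2i-1)$ for the degree of $y_I(g)$, and $|J|=j_1+\cdots+j_r$.

Let $\cI$ be the ideal of forms whose restrictions to the leaves vanish. We have $\cI^{q+1}=0$ and $c_J\in\cI^{|J|}$. In particular, $y_I(g)\wedge c_J$ is closed when $|J|=q$.

\begin{definition}
The \emph{residual secondary classes} of $\cF$ are the classes
\begin{equation*}
 y_Ic_J(\cF):=[y_I(g)\wedge c_J]\in H^{d_I+2q}(M,\R), \qquad I\neq\emptyset,\quad |J|=q.
\end{equation*}
The \emph{Weil measure} of a saturated Borel set $E\subset M$ associated with $I$ is the functional
\begin{equation*}
 W_I(E,\varphi):=\int_Ey_I(g)\wedge\varphi,
\end{equation*}
defined on the closed forms $\varphi\in\cI^q$ of degree $\dim M-d_I$.
\end{definition}

\begin{proposition}[\cite{Bo, HH}]\label{prop:invariance}
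The classes $y_Ic_J(\cF)$ and the numbers $W_I(E,\varphi)$ do not depend on the metric $g$.
\end{proposition}

\begin{example}
Up to a nonzero constant, $y_1c_1^q(\cF)$ is the Godbillon-Vey class and $W_{\{1\}}$ is the Godbillon measure.
\end{example}

\begin{lemma}\label{lem:pointwise}
There is a constant $C$, depending only on $\dim M$, such that for every metric $g$ on $Q$ and every $\varphi\in\cI^q$ we have
\begin{equation*}
 |y_I(g)\wedge\varphi|\leq C\,|\nabla g|^{d_I}\,|\varphi|.
\end{equation*}
\end{lemma}
\begin{proof}
As $\cI^{q+1}=0$, the form $y_I(g)\wedge\varphi$ only depends on the restriction of $y_I(g)$ to the leaves. Along a leaf, in a parallel frame, we have $\theta_g=g^{-1}dg$ and $d\theta_g=-\theta_g^2$. Thus $R_t=(\frac{t^2}{4}-\frac t2)\theta_g^2$ there, and $y_i(g)$ restricts to a universal multiple of $c_i(\theta_g,\theta_g^2,\ldots,\theta_g^2)$. As $c_i$ is invariant under conjugation, we may evaluate this expression in a $g$-orthonormal basis. Its norm is then at most a constant times $|\nabla g|^{2i-1}$. Taking the product over $i\in I$ gives the estimate.
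\end{proof}

\section{Holonomy Paths and Geometric Entropy}\label{sec:entropy}
In this section, we recall the definition of the entropy and introduce the random paths to which it will be compared.

\subsection{Geometric entropy}
We fix a finite regular foliated atlas $(V_\alpha)$ in the sense of~\cite{CC}. It comes with submersions $f_\alpha:V_\alpha\to T_\alpha$ onto bounded open cubes of $\R^q$, and with $C^2$ diffeomorphisms
\begin{equation*}
 \gamma_{\beta\alpha}:f_\alpha(V_\alpha\cap V_\beta)\longrightarrow f_\beta(V_\alpha\cap V_\beta), \qquad f_\beta=\gamma_{\beta\alpha}\circ f_\alpha.
\end{equation*}
We set $T=\bigsqcup T_\alpha$. For a saturated Borel set $E\subset M$ we set $E_T=\bigsqcup f_\alpha(E\cap V_\alpha)$. The Lebesgue outer measure of a set $Y$ is denoted by $|Y|$.

A \emph{word} of length $k\geq 0$ is a composition of $k$ maps $\gamma_{\beta\alpha}$. Two points $x,y\in T$ are \emph{$(n,\varepsilon)$-separated} if they lie in different components of $T$, or if $|w(x)-w(y)|\geq\varepsilon$ for some word $w$ of length $\leq n$ which is defined at both points. Let $s(n,\varepsilon,E)$ be the largest cardinality of a set of pairwise $(n,\varepsilon)$-separated points of $E_T$.

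\begin{definition}[\cite{GLW}]
The \emph{entropy} of $E$ is
\begin{equation*}
 h(E):=\sup_{\varepsilon>0}\,\limsup_{n\to\infty}\frac1n\log s(n,\varepsilon,E).
\end{equation*}
\end{definition}

\begin{remark}\label{rmk:GLW}
The number $h(M)$ is finite, but depends on the atlas. The geometric entropy $h(\cF)$ is defined by using lengths of leafwise paths instead of lengths of words. We only need the following facts (see~\cite{GLW} and~\cite[Chapter~13]{CC}). We have $h(M)\leq Ch(\cF)$, where $C$ depends on the atlas. The two numbers vanish simultaneously, and their vanishing is preserved by homeomorphisms mapping leaves onto leaves.
\end{remark}

\subsection{Stationary holonomy paths}
Let $(\chi_\alpha)$ be a smooth partition of unity with compact supports $K_\alpha\subset V_\alpha$. An \emph{edge} is a triple $e=(\alpha,\beta,x)$ with $x\in f_\alpha(K_\alpha\cap K_\beta)$. We set
\begin{equation*}
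 \gamma_e=\gamma_{\beta\alpha},\qquad s(e)=x,\qquad r(e)=\gamma_e(x),\qquad A(e)=D\gamma_e(x).
\end{equation*}
The edges form a compact space $\cD$. It is a finite disjoint union of compact subsets of $\R^q$, and so it carries a Lebesgue measure. By compactness there are positive constants $L$, $B$ and $\rho_0$ such that, for every edge $e$ with source $x$, we have $\|A(e)^{\pm1}\|\leq \exp L$, the map $\gamma_e$ is defined on the closed ball of radius $\rho_0$ about $x$, and
\begin{equation}\label{eq:taylor}
 |\gamma_e(x+z)-\gamma_e(x)-A(e)z|\leq B|z|^2 \qquad \text{for $|z|\leq\rho_0$}.
\end{equation}

A \emph{path} is a sequence of edges $\omega=(e_n)_{n\in\Z}$ such that $r(e_n)=s(e_{n+1})$. We let $\Omega$ be the compact space of paths and $\tau$ its shift. Given a path and integers $i\leq j$, we set
\begin{equation*}
 x_i=s(e_i),\qquad A_{i,j}=A(e_{j-1})\cdots A(e_i),\qquad a(i,j)=\log\|A_{i,j}\|,
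\end{equation*}
with $A_{i,i}=1$. For $k\geq 0$ we let $w_k$ be the word $\gamma_{e_{k-1}}\circ\cdots\circ\gamma_{e_0}$. The point $x_0$ is the \emph{origin} of the path.

\begin{definition}
A \emph{stationary path in $E$} is a $\tau$-invariant Borel probability measure $\bP$ on $\Omega$ under which the law of $x_0$ is absolutely continuous and is carried by $E_T$. Its \emph{Lyapunov exponent} is the function
\begin{equation*}
 \lambda(\omega):=\lim_{n\to\infty}\frac1na(0,n).
\end{equation*}
\end{definition}

We shall use the theorem of Oseledets~\cite{Os} for invertible systems in the following form. For $\bP$-almost every path the above limit exists and is also the limit of $\frac1na(-n,0)$. Moreover, there is a measurable splitting $\R^q=U(\omega)\oplus U'(\omega)$ with $U(\omega)\neq\{0\}$ and $A_{0,n}U(\omega)=U(\tau^n\omega)$, such that
\begin{equation}\label{eq:oseledets}
 \frac1n\log\big\|A_{0,n}|_{U(\omega)}\big\|\to\lambda,\qquad
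 \frac1n\log\big\|A_{-n,0}^{-1}|_{U(\omega)}\big\|\to-\lambda,\qquad
 \limsup\frac1n\log\big\|A_{0,n}|_{U'(\omega)}\big\|<\lambda.
\end{equation}

\section{Lyapunov Exponents and Entropy}\label{sec:pesin}
The aim of this section is to bound the exponent of a stationary path by the entropy. We first single out the times at which the holonomy is close to its linearization on a ball of the natural size.

\subsection{Good times}
\begin{definition}
Let $\kappa>0$ and $C_0>0$. An integer $k\geq 0$ is a \emph{$(\kappa,C_0)$-good time} of a path if, for all $0\leq i\leq j\leq k$, we have
\begin{align}
 a(0,j)&\leq a(0,k)-4\kappa(k-j)+C_0, \label{eq:good1}\\
 a(i,j)&\leq 6\kappa(j-i)+\kappa(k-j)+C_0. \label{eq:good2}
\end{align}
\end{definition}

\begin{lemma}\label{lem:density}
Let $\bP$ be a stationary path and $\kappa>0$. For almost every $\omega$ such that $4\kappa<\lambda(\omega)<6\kappa$, the upper density of the times that are not $(\kappa,C_0)$-good tends to $0$ as $C_0\to\infty$.
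\end{lemma}
\begin{proof}
We work on the invariant set $\{4\kappa<\lambda<6\kappa\}$. There the functions
\begin{equation*}
 \Phi_0(\omega)=\sup_{n\geq0}\big(a(-n,0)-6\kappa n\big), \qquad
 \Psi(\omega)=\sup_{n\geq0}\Big(\log\big\|A_{-n,0}^{-1}|_{U(\omega)}\big\|+4\kappa n\Big)
\end{equation*}
are finite almost everywhere. We have $|\Phi_0\circ\tau-\Phi_0|\leq L+6\kappa$. By Birkhoff's theorem $\frac1n\Phi_0\circ\tau^{-n}$ converges almost everywhere. The limit is $0$, since this sequence tends to $0$ in measure. Therefore, the function $\Phi=\sup_{n\geq0}(\Phi_0\circ\tau^{-n}-\kappa n)$ is finite almost everywhere. By construction~(\ref{eq:good2}) holds whenever $\Phi(\tau^k\omega)\leq C_0$.

By~(\ref{eq:oseledets}) there is $c(\omega)<\infty$ such that $a(0,j)\leq c(\omega)+\log\|A_{0,j}|_{U(\omega)}\|$ for all $j\geq0$. Writing $A_{0,j}=A_{j,k}^{-1}A_{0,k}$ we get
\begin{equation*}
 a(0,j)\leq c(\omega)+\log\big\|A_{j,k}^{-1}|_{U(\tau^k\omega)}\big\|+a(0,k)\leq c(\omega)+\Psi(\tau^k\omega)-4\kappa(k-j)+a(0,k).
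\end{equation*}
Thus~(\ref{eq:good1}) holds whenever $\Psi(\tau^k\omega)\leq C_0-c(\omega)$.

For an integer $l$, the frequency of visits of $\tau^k\omega$ to $\{\max(\Phi,\Psi)>l\}$ is the conditional probability of this set with respect to the invariant $\sigma$-algebra. It decreases to $0$ almost everywhere as $l\to\infty$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:linear}
Given $\kappa$ and $C_0$, there are $\rho_1>0$ and $C_1>0$ with the following property. Let $k$ be a $(\kappa,C_0)$-good time of a path, let $\rho\leq\rho_1$, and assume that $|y-x_0|\leq\rho\|A_{0,k}\|^{-1}$. Then $w_k$ is defined at $y$, and
\begin{equation*}
 |w_k(y)-x_k-A_{0,k}(y-x_0)|\leq C_1\rho^2.
\end{equation*}
\end{lemma}
\begin{proof}
Set $C_1=4Be^{3C_0}(e^{2\kappa}-1)^{-1}$, and choose $\rho_1$ so that $C_1\rho_1\leq e^{C_0}$ and $2e^{C_0}\rho_1\leq\rho_0$. We show by induction on $m\leq k$ that $z_m=w_m(y)-x_m$ is defined and that
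\begin{equation}\label{eq:induction}
 |z_m-A_{0,m}z_0|\leq C_1\rho^2e^{-7\kappa(k-m)},\qquad |z_m|\leq2e^{C_0}\rho\,e^{-4\kappa(k-m)}.
\end{equation}
By~(\ref{eq:good1}) we have $|A_{0,m}z_0|\leq e^{C_0}\rho\,e^{-4\kappa(k-m)}$, and so the first inequality implies the second one. For $m=0$ the first inequality is trivial.

Suppose that~(\ref{eq:induction}) holds for all $j<m$. Then $|z_j|\leq\rho_0$ for these $j$. Hence $z_m$ is defined, and~(\ref{eq:taylor}) gives $z_{j+1}=A(e_j)z_j+\zeta_j$ with $|\zeta_j|\leq B|z_j|^2$. It follows that $z_m-A_{0,m}z_0=\sum_{j<m}A_{j+1,m}\zeta_j$. Using~(\ref{eq:good2}) we obtain
\begin{align*}
 |z_m-A_{0,m}z_0|&\leq\sum_{j<m}e^{C_0+6\kappa(m-j)+\kappa(k-m)}\cdot4Be^{2C_0}\rho^2e^{-8\kappa(k-j)}\\
 &=4Be^{3C_0}\rho^2e^{-7\kappa(k-m)}\sum_{j<m}e^{-2\kappa(m-j)}\leq C_1\rho^2e^{-7\kappa(k-m)}.
\end{align*}
This closes the induction. The case $m=k$ is the desired estimate.
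\end{proof}

\subsection{Sets that are thin at many scales}
Let $b\geq2$ be an integer. A \emph{$b$-adic cube} is a set $b^{-j}(\mathbf{m}+[0,1)^q)$ with $j\geq0$ and $\mathbf{m}\in\Z^q$. Given $Y\subset\R^q$, we say that a $b$-adic cube $P$ of side $\ell$ is \emph{thin} if $Y\cap P$ is non-empty and lies within distance $\ell/b$ of some affine hyperplane. The next lemma is a finite-scale form of familiar dimension estimates (\emph{cf}.~\cite{MV, KR}).

\begin{lemma}\label{lem:thin}
There is a constant $C_q\geq 1$, depending only on $q$, such that the following holds. If $Y$ meets at most $N$ of the $b$-adic cubes of side $1$, and every point of $Y$ lies in at least $m\geq1$ thin cubes, then $|Y|\leq N(C_q/b)^{m-1}$.
\end{lemma}
\begin{proof}
Let $P$ be a thin cube of side $\ell$. Its $b$-adic subcubes of side $\ell/b$ that meet $Y$ lie within distance $(1+\sqrt q)\ell/b$ of a hyperplane. Their total volume is thus at most $C_q|P|/b$. Let $Y_i$ be the union of the thin cubes that are strictly contained in exactly $i-1$ thin cubes. These cubes are disjoint. Each cube making up $Y_{i+1}$ lies in one of the above subcubes of a cube making up $Y_i$. Hence $|Y_{i+1}|\leq(C_q/b)|Y_i|$. As $|Y_1|\leq N$ and $Y\subset Y_m$, we get the result.
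\end{proof}

\subsection{An inequality of Pesin type}
We can now prove the result announced at the beginning of the section.

\begin{theorem}\label{thm:pesin}
Let $E\subset M$ be a saturated Borel set and $\bP$ a stationary path in $E$. Then $\lambda\leq h(E)$ almost surely.
\end{theorem}
\begin{proof}
Let $\lambda'>0$ be such that $\bP(\lambda>\lambda')>0$. We have to show that $h(E)\geq\lambda'$. Choose $\kappa>0$ so that the set $\Omega'=\{\lambda>\lambda',\ 4\kappa<\lambda<6\kappa\}$ has positive probability. Fix an integer $b>\max(e^L,C_q)$.

\emph{Step 1: Choice of a set of origins.} For a path in $\Omega'$ and $j\geq1$, let $k(j)$ be the first time $k\geq 0$ such that $\|A_{0,k}\|\geq b^j$. As $b>e^L$, we have
\begin{equation}\label{eq:kj}
 b^j\leq\|A_{0,k(j)}\|<b^{j+1}.
\end{equation}
In particular, the times $k(j)$ are distinct. At least $a(0,n)/\log b-1$ of them are $\leq n$. By Lemma~\ref{lem:density}, for almost every path in $\Omega'$ there are positive integers $C_0$ and $n_0$ such that
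\begin{equation}\label{eq:many}
 \#\left\{j\geq1;\ k(j)\leq n\ \text{and $k(j)$ is $(\kappa,C_0)$-good}\right\}\geq\frac{\lambda'n}{\log b}\qquad\text{for all $n\geq n_0$}.
\end{equation}
We fix $C_0$ and $n_0$ for which~(\ref{eq:many}) holds on a subset of $\Omega'$ of positive probability. Let $K$ be the set of points of $E_T$ that are origins of paths in this subset. As the law of $x_0$ is absolutely continuous and carried by $E_T$, we have $|K|>0$.

Let $\rho_1$ and $C_1$ be as in Lemma~\ref{lem:linear}. We choose an integer $j_0\geq1$ so large that the numbers $\rho=\sqrt q\,b^{1-j_0}$ and $\varepsilon=\frac12b^{-j_0-1}$ satisfy
\begin{equation*}
 \rho\leq\rho_1,\qquad C_1\rho^2\leq\varepsilon\leq\rho_0.
\end{equation*}
Note that $K$ and $\varepsilon$ do not depend on $n$.

\emph{Step 2: Unseparated sets are thin.} Let $n\geq n_0$ and $z\in K$. Let $Y_z$ be the set of points of $K$ that are not $(n,\varepsilon/2)$-separated from $z$. It is contained in a single component of $T$. Let $x\in Y_z$, and pick a path with origin $x$ satisfying~(\ref{eq:many}). Let $j$ be one of the integers counted in~(\ref{eq:many}), and set $k=k(j)$. We claim that the $b$-adic cube $P$ of side $b^{-j-j_0}$ containing $x$ is thin for $Y_z$.

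The word $w_k$ of this path is defined at $z$. Indeed, if $w_i$ is defined at $z$ for some $i<k$, then $|w_i(z)-x_i|<\varepsilon/2\leq\rho_0$, and so $w_{i+1}$ is defined at $z$ as well. Let $y\in Y_z\cap P$. By~(\ref{eq:kj}) we have $|y-x|\leq\rho b^{-j-1}\leq\rho\|A_{0,k}\|^{-1}$. Thus Lemma~\ref{lem:linear} applies, and in particular $w_k$ is defined at $y$. As neither $x$ nor $y$ is separated from $z$, we have $|w_k(y)-w_k(x)|<\varepsilon$. Therefore,
\begin{equation*}
 |A_{0,k}(y-x)|\leq\varepsilon+C_1\rho^2\leq b^{-j_0-1}.
\end{equation*}
Let $v$ be a unit eigenvector of $A_{0,k}^*A_{0,k}$ for its largest eigenvalue. Then
\begin{equation*}
 |\langle v,y-x\rangle|\leq\|A_{0,k}\|^{-1}|A_{0,k}(y-x)|\leq b^{-j-j_0-1}.
\end{equation*}
As $v$ does not depend on $y$, this proves the claim.

\emph{Step 3: Counting.} By Step~2 every point of $Y_z$ lies in at least $\lambda'n/\log b$ thin cubes. Lemma~\ref{lem:thin} then gives
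\begin{equation*}
 |Y_z|\leq C\,(C_q/b)^{\lambda'n/\log b},
\end{equation*}
where $C$ depends neither on $n$ nor on $z$. When $z$ ranges over a maximal $(n,\varepsilon/2)$-separated subset of $K$, the sets $Y_z$ cover $K$. Hence
\begin{equation*}
 s(n,\varepsilon/2,E)\geq C^{-1}|K|\,(b/C_q)^{\lambda'n/\log b}\qquad\text{for all $n\geq n_0$}.
\end{equation*}
This shows that $h(E)\geq\lambda'(1-\log C_q/\log b)$. Letting $b\to\infty$ gives $h(E)\geq\lambda'$, as required.
\end{proof}

\section{Almost Invariant Metrics}\label{sec:metrics}
In this section, we use Theorem~\ref{thm:pesin} to construct metrics of small distortion. We fix a saturated Borel set $E\subset M$ and an exponent $p\in[1,\infty)$, and we let $\cD_E$ be the set of edges whose source lies in $E_T$.

\subsection{The linear problem}
Let $\bS$ be the unit sphere of $\R^q$. We extend the source and range maps to $\cD\times\bS$, and we define a continuous function $\sigma$ on this space, by
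\begin{equation*}
 s(e,v)=(s(e),v),\qquad r(e,v)=\Big(r(e),\frac{A(e)v}{|A(e)v|}\Big),\qquad\sigma(e,v)=\log|A(e)v|.
\end{equation*}
For $u\in C^\infty(T\times\bS,\R)$ we set $\delta u=u\circ r-u\circ s$. We also associate with $u$ the positively homogeneous function $N_u(x,v)=|v|\exp u(x,v/|v|)$ on $T\times(\R^q\setminus0)$. Then
\begin{equation}\label{eq:defect}
 \log N_u\big(r(e),A(e)v\big)-\log N_u\big(s(e),v\big)=(\sigma+\delta u)(e,v), \qquad (e,v)\in\cD\times\bS.
\end{equation}
Thus $\sigma+\delta u$ measures the failure of $N_u$ to be holonomy invariant. We equip $C(\cD\times\bS,\R)$ with the seminorm
\begin{equation*}
 \|\phi\|_{p}:=\Big(\int_{\cD_E}\max_{v\in\bS}|\phi(e,v)|^p\,de\Big)^{1/p}.
\end{equation*}

\begin{proposition}\label{prop:duality}
We have $\inf_u\|\sigma+\delta u\|_p\leq h(E)\,|\cD_E|^{1/p}$.
\end{proposition}
\begin{proof}
Let $\Delta$ be the infimum. We may assume that $\Delta>0$. By the Hahn-Banach theorem there is a linear form on $C(\cD\times\bS,\R)$ which is dominated by $\|\cdot\|_p$, vanishes on all the functions $\delta u$, and takes the value $\Delta$ at $\sigma$. It is continuous for the uniform norm, and so it is given by a signed Radon measure $\mu$. For every continuous function $f\geq0$ on $\cD$ we have
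\begin{equation*}
 \int f\,d|\mu|=\sup_{|\phi|\leq f}\int\phi\,d\mu\leq\|f\|_{L^p(\cD_E)}.
\end{equation*}
Therefore, the projection of $|\mu|$ to $\cD$ is absolutely continuous, is carried by $\cD_E$, and has mass at most $|\cD_E|^{1/p}$.

The reversal of edges $(\alpha,\beta,x)\mapsto(\beta,\alpha,\gamma_{\beta\alpha}(x))$ preserves $\cD_E$ and the Lebesgue null sets. It lifts to an involution $\iota$ of $\cD\times\bS$ which exchanges $s$ and $r$, and under which $\sigma$ and the functions $\delta u$ are odd. Write $\mu=\mu^+-\mu^-$ and set $\nu=\mu^++\iota_*\mu^-$. This is a positive measure of mass $c\leq|\cD_E|^{1/p}$, whose projection to $\cD$ is absolutely continuous and carried by $\cD_E$. Moreover,
\begin{equation*}
 \int\sigma\,d\nu=\Delta\qquad\text{and}\qquad\int\delta u\,d\nu=0\quad\text{for all $u$}.
\end{equation*}
The first equality shows that $c>0$. The second one means that $s_*\nu=r_*\nu$.

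Let $(\nu_\xi)_{\xi\in T\times\bS}$ be the conditional probabilities of $\nu$ with respect to $s$. Consider the Markov chain on $\cD\times\bS$ which moves from $(e,v)$ to a point with law $\nu_{r(e,v)}$. As $s_*\nu=r_*\nu$, the probability measure $c^{-1}\nu$ is stationary for this chain. We thus obtain a stationary sequence $(e_n,v_n)_{n\in\Z}$, each term having law $c^{-1}\nu$, such that $r(e_n,v_n)=s(e_{n+1},v_{n+1})$ almost surely. The law $\bP$ of $(e_n)_{n\in\Z}$ is a stationary path in $E$. Furthermore,
\begin{equation*}
 a(0,n)\geq\log|A_{0,n}v_0|=\sum_{0\leq j<n}\sigma(e_j,v_j).
\end{equation*}
We divide by $n$, take expectations, and let $n\to\infty$. As $|a(0,n)|\leq Ln$, we get $\int\lambda\,d\bP\geq\Delta/c$. Theorem~\ref{thm:pesin} then gives $\Delta\leq c\,h(E)$, which proves the proposition.
\end{proof}

\subsection{From gauges to metrics}
By a \emph{gauge} on a $q$-dimensional real vector space $V$ we mean a continuous function $N$ which is positive outside the origin and is positively homogeneous of degree~$1$. No convexity is assumed. Let $B_N=\{N\leq1\}$. The formula
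\begin{equation*}
 g_N^*(\xi,\xi)=\frac{1}{|B_N|}\int_{B_N}\xi(v)^2\,dv,\qquad\xi\in V^*,
\end{equation*}
defines an inner product on $V^*$ which does not depend on the normalization of the Lebesgue measure. We let $g_N$ be the dual inner product on $V$. Up to a constant, this is the Binet-Legendre metric of Matveev-Troyanov~\cite{MT}. The map $N\mapsto g_N$ commutes with linear isomorphisms.

\begin{lemma}\label{lem:BL}
If $|\log N'-\log N|\leq t$ on $V\setminus0$, then $|\log g_{N'}(v,v)-\log g_N(v,v)|\leq(2q+2)t$ for all $v\neq0$.
\end{lemma}
\begin{proof}
We have $e^{-t}B_N\subset B_{N'}\subset e^tB_N$. Hence $|B_{N'}|\geq e^{-qt}|B_N|$ and $\int_{B_{N'}}\xi^2\leq e^{(q+2)t}\int_{B_N}\xi^2$. This gives $g_{N'}^*\leq e^{(2q+2)t}g_N^*$. It remains to exchange $N$ and $N'$ and to pass to the duals.
\end{proof}

The following theorem is our substitute for the existence of an invariant metric. For $E=M$ it gives~(\ref{eq:intro}), in view of Remark~\ref{rmk:GLW}.

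\begin{theorem}\label{thm:metrics}
There is a constant $C$, independent of $E$ and $p$, such that
\begin{equation*}
 \inf_g\Big(\int_E|\nabla g|^p\Big)^{1/p}\leq C\,h(E),
\end{equation*}
where $g$ ranges over the $C^1$ metrics on $Q$.
\end{theorem}
\begin{proof}
Let $u\in C^\infty(T\times\bS,\R)$, and set $t(e)=\max_v|(\sigma+\delta u)(e,v)|$. For $m\in V_\alpha$ and $v\in Q_m\setminus0$, set $N_\alpha(v)=N_u(f_\alpha(m),df_\alpha(v))$. We define a gauge on each fiber of $Q$ by
\begin{equation*}
 \log N=\sum_\alpha\chi_\alpha\log N_\alpha,
\end{equation*}
and we let $g=g_N$ fiberwise. In a local trivialization, polar coordinates express $g^*_N$ in terms of integrals over $\bS$ involving $N^{-q}$ and $N^{-q-2}$. Thus $g$ is a $C^1$ metric.

Let $m\in K_\beta$, let $X\in T_m\cF$ be a unit vector, and let $v$ be a nonzero section of $Q$ which is parallel along the leaf near $m$. Each function $N_\alpha(v)$ is locally constant on the leaf. As $\sum_\alpha X\chi_\alpha=0$, we get
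\begin{equation*}
 X\log N(v)=\sum_\alpha(X\chi_\alpha)\big(\log N_\alpha(v)-\log N_\beta(v)\big).
\end{equation*}
Only the indices $\alpha$ with $m\in K_\alpha$ contribute. For these indices~(\ref{eq:defect}) bounds the last factor by $t(\beta,\alpha,f_\beta(m))$.

We apply Lemma~\ref{lem:BL} to the gauge $N$ on $Q_m$ and to the gauges obtained by parallel transport from nearby points of the leaf. In the limit this gives $\sup_v|X\log g(v,v)|\leq(2q+2)\sup_v|X\log N(v)|$. Therefore,
\begin{equation*}
 |\nabla g|(m)\leq C\sum_{(\alpha,\beta):\ m\in K_\alpha\cap K_\beta}t\big(\beta,\alpha,f_\beta(m)\big),
\end{equation*}
where $C$ only depends on $q$ and on the derivatives of the partition of unity. The map $f_\beta$ sends $E\cap K_\beta$ into $E_T$, and it pushes the volume of $K_\beta$ forward to a measure with bounded density. It follows that
\begin{equation*}
 \Big(\int_E|\nabla g|^p\Big)^{1/p}\leq C'\|\sigma+\delta u\|_p,
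\end{equation*}
where $C'$ does not depend on $u$, $E$ or $p$. As $|\cD_E|^{1/p}\leq\max(1,|\cD|)$, the theorem follows from Proposition~\ref{prop:duality}.
\end{proof}

\begin{remark}
When $h(E)=0$ the infimum need not be attained, and $p=\infty$ is not allowed. For instance, the suspension of a north-south diffeomorphism of the circle has zero entropy, but the distortion of every metric is bounded from below somewhere on a closed leaf with hyperbolic holonomy.
\end{remark}

\section{Vanishing of the Residual Classes}\label{sec:vanishing}
In this section, we evaluate the Weil measures on the metrics of the previous section. This gives the main result of the paper.

\begin{theorem}\label{thm:main}
Let $\cF$ be a $C^2$ foliation of any codimension on a closed manifold $M$.
\begin{enumerate}
 \item There is a constant $C$ such that, for every saturated Borel set $E$, every non-empty $I$, and every closed form $\varphi\in\cI^q$ of degree $\dim M-d_I$, we have
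 \begin{equation*}
  |W_I(E,\varphi)|\leq C\,h(E)^{d_I}\sup_M|\varphi|.
 \end{equation*}
 \item If $h(\cF)=0$, then all the Weil measures and all the residual secondary classes of $\cF$ vanish. In particular, the Godbillon-Vey class of $\cF$ is zero.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:invariance} we may compute $W_I(E,\varphi)$ with any metric $g$. Lemma~\ref{lem:pointwise} gives
\begin{equation*}
 |W_I(E,\varphi)|\leq C\sup_M|\varphi|\int_E|\nabla g|^{d_I},
\end{equation*}
where $C$ does not depend on $g$. Taking the infimum over $g$ and using Theorem~\ref{thm:metrics} with $p=d_I$ proves~(1).

Assume that $h(\cF)=0$. By Remark~\ref{rmk:GLW} we have $h(E)\leq h(M)=0$ for every $E$, and so all the Weil measures vanish. Let $|J|=q$, and let $\psi$ be a smooth closed form of degree $\dim M-d_I-2q$. The form $c_J\wedge\psi$ is closed, lies in $\cI^q$, and does not involve $g$. Hence
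\begin{equation*}
 \int_My_I(g)\wedge c_J\wedge\psi=W_I(M,c_J\wedge\psi)=0.
\end{equation*}
By Poincar\'e duality $y_Ic_J(\cF)=0$. This proves~(2).
\end{proof}

As the vanishing of the entropy is a topological property, we get the following consequence.

\begin{corollary}
Let $\cF$ be a $C^2$ foliation of a closed manifold which is topologically conjugate to a foliation with zero entropy. Then all the residual secondary classes of $\cF$ vanish.
\end{corollary}

There is also a version for group actions. Let $G$ be a finitely generated group of orientation-preserving $C^2$ diffeomorphisms of a closed oriented $q$-manifold $Z$. Its entropy is defined as in Section~\ref{sec:entropy}, by using words in a finite symmetric generating set. Integrating $y_Ic_J$ over the fibers of flat $Z$-bundles yields classes in $H^{d_I+q}(G,\R)$. For $y_1c_1^q$ this is the Bott-Thurston class.

\begin{corollary}
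If the action of $G$ on $Z$ has zero entropy, then all these classes vanish.
\end{corollary}
\begin{proof}
By Thom's theorem the real homology of $BG$ is spanned by the images of fundamental classes of closed oriented manifolds. Consider the induced flat $Z$-bundle over such a manifold. Its holonomy pseudogroup is generated by restrictions of finitely many elements of $G$, and so it has zero entropy. We then apply Theorem~\ref{thm:main}.
\end{proof}

We close with an example showing that, for $q\geq 3$, positive entropy cannot be upgraded to the conclusion of Duminy's theorem.

\begin{example}\label{ex:resilient}
Let $\cF_1$ be the weak stable foliation of the geodesic flow of a closed hyperbolic surface, so that $y_1c_1(\cF_1)\neq0$ by Roussarie's computation~\cite{GV}. Kotschick-Morita~\cite{KM} constructed foliated surface bundles over closed surfaces with area-preserving holonomy and nonzero signature. The horizontal foliation $\cF_2$ of such a bundle has codimension two, and its normal bundle $Q_2$ has $p_1(Q_2)\neq0$.

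We choose a Bott connection and a metric on $Q_2$ which are compatible with the invariant area form. The forms $y_1$ and $c_1$ of $\cF_2$ then vanish. Therefore, the residual class $y_1c_1c_2$ of the codimension three foliation $\cF_1\times\cF_2$ is a nonzero multiple of $y_1c_1(\cF_1)\times p_1(Q_2)$, and so it is not zero. However, every holonomy germ of this foliation is a product whose second factor preserves area, and hence is not a contraction. Thus no leaf is captured by a holonomy contraction, i.e., there is no resilient leaf in this sense.
\end{example}

\end{document}
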